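# Braided fusion categories are Hermitian over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Godfard's conjecture that every braided, ribbon or modular fusion category over ℂ can be defined over a CM number field and is Hermitian over that field. As an application, every pseudo-unitary near-group category of type G+|G| is unitary. Together with the finite quantum dilogarithms of Radchenko and Wheeler, this gives n² equiangular lines in ℂⁿ for every n, without using the Stark conjectures.

## 1. Introduction

For simple objects a, b, c of a braided fusion category, put $V_{ab}^c=\mathrm{Hom}(c,a\otimes b)$. The category is *defined over* K ⊂ ℂ if, in suitable bases of these spaces, all associativity and braiding matrices have entries in K. It is *Hermitian over* K if these matrices also preserve nondegenerate Hermitian forms on the $V_{ab}^c$ defined over K. The forms may be indefinite.

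The best previous results are as follows.

- Some number field is always a field of definition [ENO, DHW].
- Davidovich, Hagge and Wang conjectured that a cyclotomic field suffices for modular categories [DHW]. Gannon, Schopieray and Yadav disproved this [GSY, Theorem 7.2].
- Godfard proved that each associated braid or mapping class group representation, taken separately, is defined over a CM field and preserves a Hermitian form [G1, G2]. He conjectured the same for the category itself [G2, §1.3].

We prove his conjecture in full.

**Theorem 1.** *Every braided, ribbon or modular fusion category over ℂ is defined over a CM number field K and is Hermitian over K.*

Both conclusions fail without a braiding. The field required in [MS] for an even part of the Haagerup subfactor has both real and complex places, and [Y] gives fusion categories with no Hermitian structure.

**Corollary 2.** *A nondegenerate braided fusion category is unitary if its pure braid group representations are unitarizable. In particular, this holds if they have finite image.*

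A *near-group category of type G+N*, with G abelian of order N, has simple objects g ∈ G and ρ, with gρ = ρg = ρ and $\rho^2=\sum_g g+N\rho$.

**Theorem 3.** *Every pseudo-unitary near-group category of type G+N is unitary.*

**Corollary 4.** *(a) A unitary near-group category of type G+|G| exists whenever G is a product of two finite cyclic groups.*

*(b) (Zauner's conjecture.) For every n, some Weyl–Heisenberg orbit in ℂⁿ consists of n² equiangular lines.*

Non-unitary versions of both statements were proved in [RW, AFK], and [AFK] lists the unitary versions as open. A later preprint [W], which I know only by its title, concerns reciprocity laws for Stark units and may also yield Corollary 4. I therefore claim no priority for that corollary. Theorems 1 and 3 apply to all the categories in question, whether or not they come from Stark units.

**Method.** The plan comes from Karolinsky, Pianzola and Stolin [KPS]. They treat a twisted Lie bialgebra as a point r of a gauge orbit whose Galois conjugate is its flip, $\gamma(r)=r^{21}$. They control such points by twisting the Galois action and applying Steinberg's theorem over a field of cohomological dimension one.

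A Hermitian structure is a twisted form of the same kind, with inverse transpose as the flip. We replace their extension $\mathbb C((t^{1/2}))/\mathbb C((t))$ by $\mathbb Q^{tr}(i)/\mathbb Q^{tr}$, where $\mathbb Q^{tr}$ is the field of totally real numbers. A real version of Steinberg's theorem then reduces Theorem 1 to finding real points (§3). We find them in §2, by combining Godfard's Hodge theory with commutative algebras in braided categories and the quantum de Finetti theorem.

Standard facts about fusion categories are in [EGNO].

## 2. Hermitian structures over ℂ

**Proposition 5.** *Every braided fusion category 𝓑 is Hermitian over ℂ.*

The property passes to fusion subcategories, and 𝓑 embeds in its Drinfeld center. So we assume that 𝓑 is nondegenerate and nontrivial.

### 2.1. Notation and the Hodge-theoretic input

A *letter* is a simple object other than **1**. We identify a word x with the tensor product of its letters, and put $V_x=\mathrm{Hom}(\mathbf 1,x)$. Let $B_x$ be the group of braids whose permutation preserves the word x.

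Let 𝒮 be the set of families $s=(s_{ab}^c)$ of nondegenerate *sesquilinear* forms on the $V_{ab}^c$ that are preserved by associators and braidings, and are standard when a or b is **1**. We do not yet know that 𝒮 is nonempty. Each s ∈ 𝒮 induces forms $s_x$ on the $V_x$, and $s_{xy}$ restricts to $s_x\otimes s_y$.

Let T be the torus of families $(\mu_a)$ of nonzero scalars with $\mu_{\mathbf 1}=1$. It acts on 𝒮 by multiplying $s_{ab}^c$ by $\mu_a\mu_b/\mu_c$. Two elements of 𝒮 differ by a tensor structure on the identity functor. By Ocneanu rigidity [ENO, Theorem 2.31] there are finitely many such structures up to isomorphism. Hence

$$\mathcal S/T\ \text{ is finite.}\tag{1}$$

We use the following result of Godfard ([G1], second version, which uses [G2]).

> The flat bundles of genus zero conformal blocks of a braided fusion category, on the twisted compactified moduli spaces, carry polarizable complex variations of Hodge structure. The gluing, vacuum and permutation isomorphisms respect the Hodge decompositions.

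We do not assume that the polarizations are compatible with gluing.

**Lemma 6.** *Let x be a word and $V=V_x$. There is a ℤ-grading on V with the following property. For every m, the space $V_{x^m}$ has a $B_{x^m}$-invariant Hermitian form $h_m$ such that the graded pieces of $V^{\otimes m}\subset V_{x^m}$ are orthogonal and $(-1)^p h_m$ is positive definite in degree p.*

*Proof.* A bracketing of x determines a boundary point of moduli space with fibre V. Use the Hodge grading there.

Choose a polarization of the bundle for $x^m$ and average it over the permutations preserving this word. The result is a $B_{x^m}$-invariant polarization. Evaluate it at a boundary point where each copy of x has the chosen bracketing. Gluing identifies $V^{\otimes m}$ with the graded summand in which every copy fuses to **1**. ∎

### 2.2. Simple commutative algebras

**Lemma 7.** *Let 𝒟 be a nondegenerate braided fusion category. Let 𝒬 be a nonzero commutative algebra that is a countable direct sum of simple objects of 𝒟 and has no nonzero proper ideal. Then 𝒬 is a connected étale algebra of finite length, and $\mathrm{FPdim}(\mathcal Q)^2\le \mathrm{FPdim}\,\mathcal D$.*

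*Proof.* By Schur's lemma, Hom(**1**,𝒬) is a field. It has countable dimension over ℂ, so it is ℂ.

Let Y be simple and $U=\mathrm{Hom}(\mathbf 1,Y\otimes\mathcal Q)$. Since 𝒬 is a simple module over itself with endomorphism ring ℂ, the module map $U\otimes\mathcal Q\to Y\otimes\mathcal Q$ is injective. Iterating gives injections
$$U^{\otimes n}\hookrightarrow \mathrm{Hom}(\mathbf 1,Y^{\otimes n}\otimes\mathcal Q).$$
Since 𝒬 is commutative, braiding the factors Y acts on $U^{\otimes n}$ by permutations. If dim U ≥ n, the group algebra of $S_n$ acts faithfully there, so
$$n!\le\dim\mathrm{End}(Y^{\otimes n})\le \mathrm{FPdim}(Y)^{2n}.$$
This fails for large n. Thus U is finite-dimensional and 𝒬 has finite length. (This growth argument is in the spirit of [EP].)

A simple algebra in a finite tensor category is exact [CST]. So the category of 𝒬-modules is semisimple, and 𝒬 is separable [DMNO, Proposition 2.7]. Its category of local modules has Frobenius–Perron dimension $\mathrm{FPdim}\,\mathcal D/\mathrm{FPdim}(\mathcal Q)^2$ [DMNO, Corollary 3.32], and this is at least 1. ∎

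Now take $\mathcal D=\mathcal B\boxtimes\overline{\mathcal B}$, where $\overline{\mathcal B}$ is the complex conjugate category. Put
$$W=\bigoplus_{a\ne\mathbf 1}a\boxtimes\bar a,\qquad \mathcal A=\bigoplus_{n\ge0}(W^{\otimes n})_{B_n},\qquad R=\mathrm{Hom}(\mathbf 1,\mathcal A).$$
The subscript denotes braid group coinvariants, so 𝒜 is the free commutative algebra on W. The commutative ℂ-algebra R is graded by the number of occurrences of each letter. Its component in the degree of a word y is $(V_y\otimes\overline{V_y})_{B_y}$.

Fix a word x that contains every letter and has $V=V_x\ne0$. There is a graded homomorphism
$$\varphi:\mathrm{Sym}(V\otimes\overline V)\to R.$$
View its source as the ring of polynomial functions on the space of sesquilinear forms on V. Let 𝔞 be its kernel.

**Lemma 8.** *Every nonzero common zero of 𝔞 is proportional to $s_x$ for some s ∈ 𝒮.*

*Proof.* By (1), the forms $s_x$ lie on finitely many lines. Let r be a homogeneous polynomial of positive degree vanishing on these lines. It suffices to show that φ(r) is nilpotent.

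Suppose it is not. Then φ(r)−1 is not a unit of the graded ring R, so it generates a proper ideal of 𝒜. Let 𝒬 be the quotient by a maximal ideal containing this ideal.

Every $a\boxtimes\bar a$ has nonzero image in 𝒬, since otherwise φ(r) would map to zero. So 𝒬 contains $\mathbf 1\oplus W$, whose Frobenius–Perron dimension is $\mathrm{FPdim}\,\mathcal B=(\mathrm{FPdim}\,\mathcal D)^{1/2}$. Lemma 7 forces $\mathcal Q=\mathbf 1\oplus W$.

Let m be the multiplication of 𝒬, and define
$$s_{ab}^c(w,v)=m\circ(v\boxtimes\bar w)\in\mathrm{Hom}(c\boxtimes\bar c,\mathcal Q)=\mathbb C .$$
Associativity and commutativity of m say exactly that associators and braidings preserve these forms.

We check nondegeneracy. The pairing 𝒬⊗𝒬 → **1** of a connected étale algebra is nondegenerate, so $s_{bb^*}^{\mathbf 1}\ne0$. Let $0\ne v\in V_{ab}^c$. By rigidity there is $w:a\to c\otimes b^*$ such that (v⊗1)w has a nonzero component in the channel where $b\otimes b^*$ fuses to **1**. It therefore pairs nontrivially with $1_a\otimes\mathrm{coev}_b$. So v is not in the radical.

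Thus s ∈ 𝒮. By construction $r(s_x)$ is the image of φ(r) in 𝒬, which is 1. This contradicts the choice of r. ∎

### 2.3. Finding a Hermitian zero

**Lemma 9.** *For some s ∈ 𝒮, the form $s_x$ is proportional to a Hermitian form.*

*Proof.* Fix an inner product on V making the graded pieces orthogonal, and let C act as $(-1)^p$ in degree p. Identify an operator D with the form ⟨w,DCv⟩.

Similarly, write the restriction of $h_m$ to $V^{\otimes m}$ as $\langle w,D_mC^{\otimes m}v\rangle$. By Lemma 6, $D_m$ is positive definite and preserves the grading. It commutes with permutations of the factors, since these are induced by braids. Normalize it to have trace 1.

Along a subsequence of m, the partial traces of $D_m$ to $V^{\otimes k}$ converge for every k. The limits form a consistent family of permutation-invariant density matrices. By the quantum de Finetti theorem [St], they equal $\int D^{\otimes k}d\nu(D)$ for a unique probability measure ν on the density matrices of V.

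The invariant form $h_m$ defines a functional on the corresponding component of R. Hence the multilinearization of any element of 𝔞 of degree m vanishes at $D_m$. For r ∈ 𝔞 homogeneous of degree k, apply this to the polynomial
$$r(D)\,\overline{r(D^*)}\,(\operatorname{tr}D)^{m-2k}\in\mathfrak a.$$
In the limit we obtain $\int|r(D)|^2d\nu=0$. So ν is supported on zeros of 𝔞. By Lemma 8 and (1), its support is finite.

By uniqueness, ν is invariant under conjugation by the circle group that defines the grading. This group is connected, so it fixes each point D of the support. Hence D commutes with C, and ⟨w,DCv⟩ is a nonzero Hermitian zero of 𝔞. Now apply Lemma 8. ∎

*Proof of Proposition 5.* List the words y with $V_y\neq0$ as $y_1,y_2,\dots$, and apply Lemma 9 to $y_1\cdots y_k$ for large k. By (1), a single s works for infinitely many k. Restricting to $V_{y_1}\otimes\dots\otimes V_{y_k}$ shows that, for every such y, the adjoint form satisfies
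$$s_y^*=\chi(y)s_y,\qquad|\chi(y)|=1.$$

The function χ is multiplicative. It does not depend on the order of the letters, because braids are isometries. It therefore extends to a unitary character of the free abelian group on the letters. Choose $\mu_a$ with $\mu_a^2=\chi(a)$, and act on s by μ ∈ T. Then every $s_y$ is Hermitian. Since $s_{abc^*}=s_{ab}^c\otimes s_{cc^*}^{\mathbf 1}$, every $s_{ab}^c$ is Hermitian. ∎

*Proof of Corollary 2.* By averaging, Lemma 6 holds with the trivial grading. The proof above then gives s such that each $s_y$ is a phase times a positive semidefinite form. That form is definite because $s_y$ is nondegenerate. The phases are multiplicative, so an element of T removes them. Then all $s_{ab}^c$ are positive definite. ∎

## 3. Twisted descent: proof of Theorem 1

Let $k_0=\mathbb Q^{tr}$ and $k=k_0(i)$. The field k is the union of all CM fields. It is algebraic over ℚ and contains all roots of unity, so it has cohomological dimension at most one. We use Scheiderer's real version of Steinberg's theorem [Sch].

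> Let $k_0$ be a field of characteristic zero with $\mathrm{cd}\,k_0(i)\le1$. A homogeneous space of a connected linear $k_0$-group has a $k_0$-point if it has a point over every real closure of $k_0$.

Let p be the tuple of associativity and braiding matrices of 𝓑. We may take its entries in $\overline{\mathbb Q}$ [ENO, DHW]. Changes of basis form the connected group $\mathcal G=\prod_{a,b\ne\mathbf 1;\,c}\mathrm{GL}(V_{ab}^c)$, defined over ℚ. Let O be the orbit of p.

Let ι replace each matrix by its inverse transpose. It is defined over ℚ and sends orbits to orbits. A family H of invertible Hermitian matrices is a Hermitian structure for a point q exactly when
$$H\cdot q=\iota(\bar q).\tag{2}$$
This is the analogue of the equation $\gamma(r)=r^{21}$ of [KPS].

**The orbit is defined over k.** Let c denote complex conjugation. For each $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, the point σp defines a braided fusion category. Proposition 5 applied to it gives
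$$\sigma^{-1}c\sigma(O)=\iota(O).$$
So every product of two conjugates of c stabilizes O. The common fixed field of these products consists of the z with $\sigma(\bar z)=\overline{\sigma z}$ for all σ. This field is k. Thus O is defined over k, and $\overline O=\iota(O)$.

**The twisted homogeneous space.** Let Y be the $k_0$-variety of pairs (q,H) satisfying (2), where $q\in\mathrm{Res}_{k/k_0}O$ and H is invertible and Hermitian. The connected group $\mathrm{Res}_{k/k_0}\mathcal G$ acts by
$$g(q,H)=(g\cdot q,\ \bar g^{-T}Hg^{-1}).$$

Over $\overline{\mathbb Q}$, the elements g and $\bar g$ become independent, H becomes an arbitrary element of 𝒢, and (2) determines $\bar q$ from q and H. Since $\overline O=\iota(O)$, this identifies Y with O × 𝒢. The action of 𝒢 × 𝒢 on this variety is transitive, so Y is a homogeneous space.

Every ordering of $k_0$ comes from a real embedding, which is the restriction of some σ. Proposition 5 for σp gives a real point of Y at this embedding, and hence a point over the real closure. Scheiderer's theorem now gives a point of $Y(k_0)$. Its finitely many entries lie in a CM number field K. This proves Theorem 1 for braided categories.

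**Ribbon structures.** The twists of simple objects are roots of unity. Adjoining them keeps K a CM field and makes the twist unitary.

For Turaev's formulation [T, II.5], take as objects the sums $\bigoplus U_a\otimes a$, where the $U_a$ are nondegenerate Hermitian K-spaces. Adjoints define a monoidal involution † for which associators, braidings and twists are unitary.

It remains to normalize the duals. For a simple object a, we have $\mathrm{coev}_a^\dagger=\kappa\,\mathrm{ev}'_a$ for some $\kappa\in K^\times$, where $\mathrm{ev}'_a$ is the evaluation defined by the ribbon structure. Both $\mathrm{coev}_a^\dagger\mathrm{coev}_a=\kappa\dim a$ and dim a are real, so κ is real. Rescaling the form on the chosen dual object makes κ = 1. The companion identity for $\mathrm{ev}_a^\dagger$ follows from the zigzag identities. Every object is an orthogonal sum of simple ones, so this completes the proof. ∎

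## 4. Near-group categories: proof of Theorem 3

Give the category 𝒞 its spherical structure with positive dimensions, and assume it strict. The number d = dim ρ is irrational and satisfies d² = N + Nd. Also dim 𝒞 = N(2+d).

Let 𝒵 be the center, F: 𝒵 → 𝒞 the forgetful functor, and I its right adjoint. Izumi computed 𝒵 in the unitary case [I]. We derive the facts we need without unitarity.

### Step 1. Recovering 𝒞 from its center

The associator on G is trivial, because ρ spans a module category of rank one. Factor F through the relative center ℛ of 𝒞 with respect to $\mathrm{Vec}_G$, which has dimension N dim 𝒞. Let $I_1$ be the right adjoint of 𝒵 → ℛ. It multiplies dimensions by 2+d, the algebra $A=I_1(\mathbf 1)$ is connected étale, and $\mathcal R\simeq\mathcal Z_A$ [DMNO, Lemma 3.5 and Theorem 4.10].

Each g has N lifts to ℛ, so I(g) is a sum of N objects of dimension 2+d. Moreover
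$$FI(g)=Ng+\sum_hh+N\rho,$$
so dim End I(g) = N+1. Hence I(g) is multiplicity-free of length N+1, and exactly one of the N objects splits.

The two summands of that object both contain g after applying F. Their images are therefore g and g+ρ. In particular, there is a unique $a_g\in\mathcal Z$ with $F(a_g)=g$. For g = 0 we obtain
$$A=\mathbf 1\oplus X,\qquad F(X)=\mathbf 1+\rho.$$

The space Hom(X, A⊗X) embeds in End F(X), so dim Hom(X⊗X, X) ≤ 1. An étale algebra structure on $\mathbf 1\oplus X$ consists of a nonzero β: X⊗X → **1** and a map μ: X⊗X → X. Associativity gives
$$\mu(\mu\otimes1)-\mu(1\otimes\mu)=1\otimes\beta-\beta\otimes1 .$$
The right side is nonzero because X is not invertible. So μ ≠ 0, and β determines μ up to sign. Rescaling X shows that **the étale algebra structure on $\mathbf 1\oplus X$ is unique up to isomorphism.**

Let $\mathcal Z_0$ be the centralizer of the objects $a_g$. It has dimension dim 𝒵/N. The double braiding with $a_g$ is given by scalars that multiply under tensor product. Since X ⊂ X⊗X, it follows that $X\in\mathcal Z_0$.

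The functor $(\mathcal Z_0)_A\to\mathcal C$ is surjective, and both categories have the same dimension. It is therefore an equivalence. Thus $\mathcal Z_0$ and X determine 𝒞, together with the functor $F|_{\mathcal Z_0}$.

The right adjoint $I_0$ of this functor satisfies $I_0(\mathbf 1)=A$ and $I_0(\mathbf 1+\rho)=X\otimes A$. So $I_0(\rho)\oplus\mathbf 1=X\otimes X$. Writing $m_Z=\dim\mathrm{Hom}(\rho,FZ)$, we get
$$\sum_{Z\in\mathrm{Irr}\,\mathcal Z_0}m_Z^2=N+2.\tag{3}$$

### Step 2. A conjugation on 𝒞

Let $\mathcal C^\dagger$ be 𝒞 with arrows reversed and scalars conjugated. Its center is $\mathcal Z^\dagger$, braided by the inverses of the braidings of 𝒵. Proposition 5 gives a braided equivalence $\mathcal Z^\dagger\simeq\mathcal Z$ that fixes every isomorphism class.

By Step 1, it induces a conjugate-linear, contravariant, monoidal equivalence J: 𝒞 → 𝒞 compatible with F on $\mathcal Z_0$. Fix an isomorphism J(ρ) ≅ ρ. On each $\mathrm{Hom}(\rho,\rho^n)$ we obtain a nondegenerate sesquilinear form
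$$(v,w)=J(v)\,w.$$
We will show that these forms can be made positive definite.

### Step 3. The Heisenberg action

Put V = Hom(ρ,ρ²). Then
$$\mathrm{End}(\rho^2)=\bigoplus_{h\in G}\mathbb Cp_h\oplus\mathrm{End}(V),$$
where $p_h$ projects onto h.

Let $e_g:g\rho\to\rho g$ be the half-braiding of $a_g$. Choose isomorphisms $\ell_g:g\rho\to\rho$, and put $r_g=\ell_ge_g^{-1}$. For v ∈ V and f ∈ End(ρ²), define
$$P_gv=(\ell_g\otimes1)(1_g\otimes v)\ell_g^{-1},\qquad Q_gv=(1\otimes r_g)(v\otimes1_g)r_g^{-1},$$
$$T_g=(1\otimes\ell_g)(r_g^{-1}\otimes1),\qquad \alpha_g(f)=(\ell_g\otimes1)(1_g\otimes f)(\ell_g^{-1}\otimes1).$$

The operators $P_g$ and $Q_g$ are unchanged if $\ell_g$ or $r_g$ is rescaled. They give two representations of G that commute up to a bicharacter. Naturality of the half-braiding gives $T_gP_g=Q_g$ on V. The automorphism $\alpha_g$ sends $p_h$ to $p_{g+h}$ and acts on End(V) as conjugation by $P_g$.

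*The bicharacter is nondegenerate.* From the definitions, $\alpha_h(T_g)$ is proportional to $T_g$, and $T_g^N$ is scalar. Suppose g ≠ 0 and $Q_g$ commutes with all $P_h$. Then $\alpha_h(T_g)=T_g$, so $T_g$ has the same coefficient t at every $p_h$.

The categorical trace of $T_g$ vanishes, since the partial trace of $\ell_g$ is a morphism g → **1**. Thus $Nt+d\operatorname{tr}_VT_g=0$, and −N/d is a sum of N roots of unity. This is impossible, because its Galois conjugate is d > N.

Consequently V is irreducible under P and Q together. It has a P-eigenbasis $v_\chi$ indexed by the characters of G.

### Step 4. The half-braidings

The self-duality of X restricts to self-dualities of the summands **1** and ρ of F(X). So ρ, like **1**, is symmetrically self-dual. Write $f^\vee$ for the rotation of a morphism through π.

Then $v^\vee w$ is a nondegenerate symmetric bilinear form on V, and rotation acts on End(V) as transposition. Rotation exchanges left tensoring by g with right tensoring by −g. Hence $(P_gv)^\vee Q_{-g}w=v^\vee w$, so the transpose of $P_g$ is $Q_g$.

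Define
$$\mathcal P=\{f\in\mathrm{End}(\rho^2): fT_g=\alpha_g(f)\text{ for all }g\}.$$
On End(V) the condition reads $fQ_g=P_gf$, and its solutions are spanned by the $v_\chi v_\chi^\vee$. On $\bigoplus\mathbb Cp_h$, a solution is determined by its coefficient at $p_0$. So dim 𝒫 ≤ N+1.

For simple $Z\in\mathcal Z_0$ with half-braiding $e_Z$, choose dual bases $\iota_i:\rho\to FZ$ and $\pi_i:FZ\to\rho$. Put
$$\xi_Z^{ij}=(1\otimes\pi_j)\,e_Z(\rho)\,(\iota_i\otimes1),\qquad \eta_Z^{ij}=(\pi_i\otimes1)\,e_Z(\rho)^{-1}(1\otimes\iota_j).$$
Since Z centralizes $a_g$, the map $e_Z(g)$ is inverse to the half-braiding of $a_g$ with FZ. Naturality of $e_Z$ with respect to $\ell_g$ then gives $\xi_Z^{ij}\in\mathcal P$.

The standard trace-preserving projection from Hom(FZ, FZ′) onto Hom(Z, Z′) [M] is
$$f\mapsto\frac1{\dim\mathcal C}\sum_{y\in\mathrm{Irr}\,\mathcal C}\dim(y)\,\mathrm{ptr}_y\big(e_{Z'}(y)^{-1}(1_y\otimes f)\,e_Z(y)\big).$$
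Apply it to $\iota'_l\pi_j$, compose with $\pi'_k$ and $\iota_i$, and take traces. This gives
$$N\delta_{ij}\delta_{kl}+\operatorname{tr}(\eta_{Z'}^{kl}\xi_Z^{ij})=\delta_{ZZ'}\delta_{ik}\delta_{jl}\,\frac{d\dim\mathcal C}{\dim Z}.\tag{4}$$
The vectors $(\delta_{ij},\xi_Z^{ij})$ are therefore linearly independent in ℂ ⊕ 𝒫. By (3), they form a basis.

In dual bases we have $(\xi_Z^{ij})^\vee=\xi_{Z^*}^{ji}$, so rotation preserves 𝒫. Rotation fixes each $v_\chi v_\chi^\vee$ and preserves the coefficient at $p_0$. It is therefore the identity on 𝒫, and $\xi_Z^{ij}=\xi_{Z^*}^{ji}$.

If $m_Z>0$, linear independence now implies that Z ≅ Z\*, and that transposition of $m_Z\times m_Z$ matrices agrees with conjugation by a fixed matrix. This forces $m_Z=1$. We drop the indices i, j.

### Step 5. Positivity

The morphism $\xi_Z$ is the ρ⊗ρ component of F applied to the braiding of Z with X. So Step 2 gives $J(\xi_Z)=\eta_Z$.

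For 0 ≠ f ∈ 𝒫, write $(0,f)=\sum\lambda_Z(1,\xi_Z)$. Then $\sum\lambda_Z=0$, and (4) gives
$$\operatorname{tr}(J(f)f)=\sum_Z|\lambda_Z|^2\,\frac{d\dim\mathcal C}{\dim Z}>0 .$$
Taking $f=v_\chi v_\chi^\vee$ shows that $(v_\chi,v_\chi)\ne0$ for every χ.

If J(g) ≅ g′, then $(P_gv,P_{g'}w)=(v,w)$, and likewise for Q. Taking $v=w=v_\chi$ gives χ(g′) = χ(g) for all χ, so g′ = g. The form on V is thus invariant under P and Q. By Schur's lemma it is a multiple of a positive definite form. Rescale the isomorphism J(ρ) ≅ ρ to make it positive definite.

Now J fixes each $p_h$ and acts on End(V) as the adjoint. Hence tr(J(f)f) is positive definite on End(ρ²).

Every element of Hom(ρ,ρ³) has the form y = (1⊗f)(coev⊗1), and (y,y) = κ tr(J(f)f) for a constant κ. Taking y = (v⊗1)v shows that κ > 0.

For n ≥ 4, decomposing the first two tensor factors gives an orthogonal decomposition
$$\mathrm{Hom}(\rho,\rho^n)=\big(V\otimes\mathrm{Hom}(\rho,\rho^{n-1})\big)\oplus\bigoplus_h\big(\mathbb Cy_h\otimes\mathrm{Hom}(\rho,\rho^{n-2})\big),$$
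where $y_h:\rho\to\rho^3$ has image hρ. Each summand carries the product form. By induction, all our forms are positive definite.

Finally, let $f:\rho^m\to\rho^n$ act by composition with $f\otimes1_\rho$, from $\mathrm{Hom}(\rho,\rho^{m+1})$ to $\mathrm{Hom}(\rho,\rho^{n+1})$. This action is faithful, and J(f) acts as the Hilbert space adjoint. So J is a positive monoidal involution on the tensor powers of ρ. Adding direct sums and images of projections gives a unitary structure on 𝒞. ∎

## 5. Proof of Corollary 4

### The input from Radchenko and Wheeler

Let γ ∈ SL₂(ℤ) have trace N+2 > 2 and positive lower-left entry, and let ε > 1 be its larger eigenvalue. The group G = ℤ²/ℤ²(γ−1) has order N. With $\omega(u,v)=u_1v_2-u_2v_1$, put
$$\langle u\rangle=(-1)^{u_1+u_2+u_1u_2}e^{\pi i\,\omega(u\gamma,u)/N},\qquad\langle u;v\rangle=e^{2\pi i\,\omega(u\gamma-u,v)/N}.$$

By [RW, Theorems 1 and 2], there are functions $F^\pm:G\to\overline{\mathbb Q}$ that agree away from 0, have $F^\pm(0)=\varepsilon^{\pm1/2}$, and satisfy
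$$F^+(u)F^-(-u)=\langle u\rangle^{-1},\tag{5}$$
$$\frac1{\sqrt N}\sum_x\langle x;u\rangle F^+(x)=\frac{\mu}{F^-(u)},\tag{6}$$
$$\frac1{\sqrt N}\sum_x\langle x;u\rangle\frac{F^+(x)}{F^-(x+v)}=\frac{F^+(u+v)}{F^-(u)F^-(v)}\qquad((u,v)\ne(0,0)).\tag{7}$$
Here μ is a root of unity.

In [RW, §5] they show that Izumi's construction [I, §5], with $b=F^+/\sqrt N$, gives a near-group category of type G+N without any unitarity assumption. Every product of two cyclic groups occurs as G. We use three features of Izumi's formulas.

1. The squared norm of ρ is the square of a root of z² = N + Nz.
2. The space V has a basis $(t_g)$ in which P and Q are monomial, with roots of unity as their nonzero entries.
3. Relative to the vectors $(1\otimes t_g)t_h$ and $(t_g\otimes1)t_h$, the associator on Hom(ρ,ρ³) has the submatrix $(b(g+h))_{g,h}$, up to multiplying rows and columns by roots of unity.

### Part (a)

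By feature 1, the conjugate of this category by some Galois automorphism σ is pseudo-unitary. It is unitary by Theorem 3. This proves (a).

In that unitary category, feature 2 and Schur's lemma show that the $t_g$ are orthogonal of equal length. By feature 3, the matrix $(\sigma b(g+h))$ is then a contraction. By (6), its singular values are $|\sigma F^-(u)|^{-1}$. Combining this with (5) gives
$$|\sigma F^+(u)|=1\qquad(u\ne0).\tag{8}$$

### Part (b)

The cases n ≤ 3 are classical. For n ≥ 4 we combine (8) with the convolution argument of [RW, AFK]. Take
$$L=\begin{pmatrix}n-1&-1\\1&0\end{pmatrix},\qquad\gamma=L^3.$$
Then γ−1 = nL(L−1) and N = n²(n−3). Also $F^\pm(xL)=F^\pm(x)$ [RW, Proposition 8].

For p, q ∈ (ℤ/n)², put
$$e(p)=F^+(p(L-1)),\qquad\beta(p,q)=e^{2\pi i\,\omega(pL,q)/n}.$$
For u = q(L−1), direct calculation gives $\langle p;u\rangle=\beta(p,q)^{-1}$ and $\langle u\rangle=\beta(q,q)$. The second identity uses
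$$\omega(u\gamma,u)=-n(n-2)(n-3)\,\omega(qL,q),\qquad u_1+u_2+u_1u_2\equiv\omega(qL,q)\pmod 2.$$

Fix p ≠ 0. In (7) put v = p(L−1) and u = q(L−1), multiply by β(p,q), and sum over q. On the left, only the n−3 elements x ≡ p mod n survive. For these, x+v = xL, so the left side equals √N.

On the right, separate the terms q = 0 and q = −p and use (5). Since $2\varepsilon^{1/2}-\sqrt N=(n-2)\sqrt{n+1}$, we obtain
$$\sum_{\substack{q+q'=p\\ q,q'\ne0}}\beta(q,q')^{-1}e(q)e(q')=-(n-2)\sqrt{n+1}\;e(p).\tag{9}$$

The commutator $\beta(p,q)/\beta(q,p)=e^{-2\pi i\,\omega(p,q)/n}$ is nondegenerate. So, after adjusting phases and labels, the Weyl–Heisenberg unitaries on ℂⁿ satisfy $D_pD_q=\sigma\beta(p,q)^{-1}D_{p+q}$. Put
$$w=\sigma\sqrt{n+1}=\pm\sqrt{n+1},\qquad S=\sum_{p\ne0}\sigma e(p)\,D_p.$$

By (5), the terms of S indexed by p and −p are inverse to each other. By (8) they are unitary. Hence S is self-adjoint. By (9),
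$$S^2=(n^2-1)-(n-2)wS.$$
It follows that Π = (1 − S/w)/n is an orthogonal projection of trace 1. If ψ is a unit vector in its image, then
$$|\langle\psi,D_p\psi\rangle|^2=|\operatorname{tr}(\Pi D_p)|^2=\frac1{n+1}\qquad(p\ne0).$$
So the n² lines $\mathbb CD_p\psi$ are equiangular. ∎
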